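# Heights of Hecke correspondences on unitary Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** The square of an integral model of a compact $\mathrm U(n-1,1)$ Shimura variety carries an arithmetic diagonal, Hecke correspondences, and a metrized line bundle of modular forms. We express their arithmetic intersection number in terms of logarithmic derivatives of adjoint $L$-functions of cuspidal automorphic representations. This gives, for every $n$, the non-Artinian Colmez formula conjectured by Chen–Lu–Zhang. We impose two local hypotheses on the Hecke operator, and the formula holds up to logarithms of bad primes and a constant depending only on $n$.

## 1. Introduction

The Chowla–Selberg formula computes the height of a CM elliptic curve from the logarithmic derivative of a Dirichlet $L$-function. It has been generalized in two directions. Enlarging the CM field leads to the averaged Colmez formula of Andreatta–Goren–Howard–Madapusi Pera [AGHM18] and Yuan–Zhang [YZ18]. Replacing the CM point by a whole Shimura variety leads to arithmetic volumes. These were computed for modular curves by Bost and Kühn, for $\mathrm{GU}(n-1,1)$ by Bruinier–Howard [BH21], and for unitary groups over CM fields by Guo [Guo26].

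Only Artin $L$-functions occur in these results. Chen, Lu and Zhang [CLZ26] have proposed an arithmetic Lefschetz formula, in which every automorphic representation $\pi$ in the cohomology contributes $L'(0,\pi,\mathrm{Ad})/L(0,\pi,\mathrm{Ad})$. The averaged Colmez formula is the case of $\mathrm U(1)$, and the volume formula of [BH21] can be viewed as the contribution of the trivial representation. They have announced a proof for $\mathrm U(2)$. Over function fields, there are volume formulas due to Feng–Yun–Zhang [FYZ26] and formulas for adjoint $L$-functions due to Wang [Wan26].

Here we treat $\mathrm U(n)$ for every $n$.

### 1.1. The height formula

Let $E$ be a CM field whose maximal totally real subfield $F$ has degree $d\ge2$. Fix a CM type $\Phi$ and $\tau_0\in\Phi$. Let $V$ be an $E$-hermitian space of dimension $n\ge 2$, of signature $(n-1,1)$ at $\tau_0$ and positive definite at the other infinite places. Set $G=\mathrm U(V)$, and fix a neat compact open subgroup $K=\prod K_v\subset G(\mathbb A_f)$.

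Let $\mathfrak d$ be a multiple of $n!\operatorname{disc}(E)$ such that $K_v$ is the stabilizer of a self-dual lattice for all $v\nmid\mathfrak d$. Let $k\subset\mathbb C$ be a large number field. Enlarging $\mathfrak d$ if necessary, fix an abelian scheme $A_0$ over $\mathcal O_k[1/\mathfrak d]$ of CM type $(\mathcal O_E,\Phi)$, principally polarized away from $\mathfrak d$.

The moduli problem of Rapoport–Smithling–Zhang [RSZ20], recalled in §2 of [MZ24], provides a smooth projective scheme
$$\mathcal X\to\operatorname{Spec}\mathcal O_k[1/\mathfrak d]$$
of relative dimension $n-1$. It parametrizes polarized abelian schemes $A$ with $\mathcal O_E$-action and level structure, and $\mathcal X(\mathbb C)$ is the Shimura variety of $G$ of level $K$. The line bundle of modular forms is defined by
$$\mathcal L^{-1}=\operatorname{Lie}(A_0)_{\tau_0}\otimes\operatorname{Lie}(A)_{\bar\tau_0}.$$
We metrize it using the polarizations and the hermitian pairing of §2.1 of [YZ18]. Its Chern form $\Omega$ is a Kähler form. Let $\widehat\Delta=(\Delta,g)$ be the diagonal of $\mathcal X\times\mathcal X$, endowed with the Green current that has harmonic curvature and vanishing harmonic projection.

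Let $f=\otimes f_v$ be a $\overline{\mathbb Q}$-valued element of the Hecke algebra of level $K$, with $f_v=1_{K_v}$ for $v\nmid\mathfrak d$. It determines a combination $\mathcal T(f)$ of finite étale correspondences on $\mathcal X$. Its Lefschetz number and its height are
$$\operatorname{Lef}(f)=\sum_i(-1)^i\operatorname{tr}\big(f\mid H^i(\mathcal X(\mathbb C),\mathbb C)\big),\qquad \operatorname{ht}(f)=\frac{\widehat{\deg}\big(\widehat\Delta\cdot\mathrm{pr}_1^*\widehat{\mathcal L}\mid\mathcal T(f)\big)}{[k:\mathbb Q]}.$$
The height is well defined modulo $\sum_{p\mid\mathfrak d}\overline{\mathbb Q}\log p$. We write $\equiv$ for congruence modulo this space.

Call $f$ *simple* if there are distinct places $v_0,v_1\mid\mathfrak d$, split in $E$, such that

- $f_{v_0}$ is a cusp form on $G(F_{v_0})=\mathrm{GL}_n(F_{v_0})$, and
- $f_{v_1}$ is supported on regular semisimple elements.

Let $\mathcal A$ be the set of cuspidal representations $\Pi$ of $\mathrm{GL}_n(\mathbb A_E)$ that have the infinitesimal character of the trivial representation, and for which $L(s,\Pi,\mathrm{As}^{(-1)^{n-1}})$ has a pole at $s=1$. If $\Pi$ is the base change of a representation $\pi$ of a unitary group, the adjoint $L$-function of $\pi$ is the other Asai $L$-function
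$$L(s,\Pi,\mathrm{Ad})=L(s,\Pi,\mathrm{As}^{(-1)^n}).$$
It is finite and nonzero at $s=0$. Let $\operatorname{Lef}_\Pi(f)$ be the part of $\operatorname{Lef}(f)$ coming from cohomology with the Hecke eigenvalues of $\Pi$ at the split places $v\nmid\mathfrak d$.

**Theorem A.** *There is a constant $c_n$, depending only on $n$, with the following property. For all data as above and every simple $f$, we have $\operatorname{Lef}(f)=\sum_{\Pi\in\mathcal A}\operatorname{Lef}_\Pi(f)$ and*
$$\operatorname{ht}(f)\equiv\sum_{\Pi\in\mathcal A}\operatorname{Lef}_\Pi(f)\left(c_n-\frac1{nd}\,\frac{L'(0,\Pi,\mathrm{Ad})}{L(0,\Pi,\mathrm{Ad})}\right).$$

The hypothesis at $v_1$ does not restrict the representations that can be reached.

**Corollary B.** *Let $\pi$ be an irreducible representation of $G(\mathbb A_f)$ that has nonzero multiplicity in $\sum(-1)^iH^i(\mathcal X(\mathbb C),\mathbb C)$ and is supercuspidal at a split place. After shrinking $K$ at an auxiliary place $v_1$ and enlarging $\mathfrak d$, there is a linear combination $f$ of simple functions with $\operatorname{Lef}(f)\ne0$ that kills every constituent not isomorphic to $\pi$ away from $v_1$. For every such $f$,*
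$$\frac{\operatorname{ht}(f)}{\operatorname{Lef}(f)}\equiv c_n-\frac1{nd}\,\frac{L'(0,\pi,\mathrm{Ad})}{L(0,\pi,\mathrm{Ad})}.$$

### 1.2. The cycle of fixed points

The intersection of $\mathcal T(f)$ with the diagonal is a sum of $1$-cycles $\mathcal C(\alpha,f)$ indexed by characteristic polynomials $\alpha$. These are the derived CM cycles of Zhang [Zha21]. They have vertical components, and their horizontal components have CM by non-maximal orders.

In §2.2 we attach to $\alpha$ and $f$ a Dirichlet series $L(s,\alpha)$, whose good Euler factors count the lattices over such an order. Let $D(\alpha)\in F^\times$ be the normalized discriminant of §2.1.

**Theorem C.** *If $\alpha$ is irreducible, and all conjugates of its roots have absolute value $1$, then*
$$\operatorname{ht}_{\widehat{\mathcal L}}\,\mathcal C(\alpha,f)\equiv-\frac{2^{1-nd}}{d}\Big(L'(0,\alpha)+\tfrac12L(0,\alpha)\log|\mathrm{Nm}_{F/\mathbb Q}D(\alpha)|\Big).$$

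### 1.3. Connections with the Chen–Lu–Zhang conjecture

Theorem A falls short of the full conjecture in three ways:

- It assumes that $F\ne\mathbb Q$ and that $f$ is simple. In particular, it says nothing about the trivial representation.
- It ignores the primes dividing $\mathfrak d$.
- The constant $c_n$ is given by a local formula (5.4) that we do not evaluate. We expect, but do not prove, that $c_n\equiv-\frac1n\sum_{i<j}(\Gamma_{\mathbb C}'/\Gamma_{\mathbb C})(j-i)$.

The strategy of comparing $\operatorname{ht}(f)$ with the derivative of a relative trace formula for Asai $L$-functions, in the style of Jacquet–Zagier [JZ87], is due to Chen–Lu–Zhang. They have also announced the comparison of values at $s=0$. We know their work only from lectures and announcements, and our non-archimedean identities may overlap with theirs.

Our main device is archimedean. We use test functions supported on pairs consisting of a matrix and a cyclic vector. Their orbital integrals are arbitrary smooth functions of $\alpha$, on which the center of the enveloping algebra acts by Calogero–Sutherland operators. To first order in $s$, these operators reproduce the differential equations satisfied by the Green current of the diagonal. This eliminates the non-cohomological spectrum without computing any archimedean zeta integral.

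Similar support conditions are used at finite places by Disegni–Zhang [DZ24]. The idea of letting a vector tend to zero in the Jacquet–Rallis comparison is due to Xiao [Xia18], and a related limit of special cycles appears in [Che24].

### 1.4. Outline of the paper

In §2 we construct the relative trace formula. In §3 we integrate the Green current over a Hecke correspondence. In §4 we prove Theorem C from the averaged Colmez formula and the arithmetic fundamental lemma. In §5 we compare spectral expansions, and prove Theorem A and Corollary B.

### 1.5. Notation and conventions

We fix a simple $f$, and set
$$\kappa=2^{1-nd},\qquad\rho=\big(\tfrac{n-1}2,\dots,\tfrac{1-n}2\big).$$
Let $\eta$ be the quadratic character of $E/F$. Let $\tilde\eta$ be a unitary Hecke character of $E$ that extends it and is unramified outside $\mathfrak d$; its values at finite places are algebraic. Characters are evaluated on matrices through the determinant. Global $L$-functions omit their archimedean factors.

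We identify $E_v=\mathbb C$ for $v\mid\infty$ using $\Phi$. Green currents follow the conventions of [BGS94]. All heights are divided by $[k:\mathbb Q]$, so $k$ may be enlarged freely.

## 2. Eisenstein series and orbital integrals

We attach a Dirichlet series to each characteristic polynomial, and expand a sum of these series in terms of Asai $L$-functions.

### 2.1. Stable orbital integrals

Let $\mathcal B$ be the smooth $F$-variety of monic $\alpha\in E[t]$ of degree $n$ with $\alpha(t)=\alpha(0)t^n\bar\alpha(t^{-1})$. If $\alpha$ has roots $x_i$, put $D(\alpha)=\prod_{i\ne j}(1-x_i/x_j)$. Call $\alpha$ *regular* if $D(\alpha)\neq0$.

The algebra $E_\alpha=E[t]/(\alpha)$ has an involution extending conjugation, with $\bar t=t^{-1}$. Denote its fixed ring by $F_\alpha$ and its norm one torus by $T_\alpha$, and put $\eta_\alpha=\eta\circ\mathrm{Nm}_{F_\alpha/F}$.

For regular $\alpha$ and $\xi\in F_\alpha^\times$, let $V_\xi$ be $E_\alpha$ with the form $\mathrm{Tr}_{E_\alpha/E}(\xi x\bar y)$. Conjugacy classes in $\mathrm U(V)$ with characteristic polynomial $\alpha$ correspond to classes of $\xi$ modulo norms with $V_\xi\cong V$. This holds both locally and globally.

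If $\alpha$ is irreducible over $E$, every adelic class comes from a unique rational class. Indeed, the only obstruction is $\prod_v\eta_\alpha(\xi_v)$, which is trivial by the product formula for $\det V$. Uniqueness is Hasse's norm theorem.

Give $K_v$ volume $1$. For finite $v$, give $T_\alpha(F_v)=E_{\alpha,v}^\times/F_{\alpha,v}^\times$ the quotient of the measures for which the unit groups have volume $1$. At infinity, give circles volume $1$, and give $\mathbb C^\times=\{e^{r+i\theta}\}$ the measure $dr\,d\theta/2\pi$. Let $\mathrm{SO}(\alpha,f_v)$ be the sum of the orbital integrals of $f_v$ over all classes with characteristic polynomial $\alpha$.

Let $\mathcal B^j\subset\mathcal B(\mathbb R)$ be the set of regular polynomials with exactly $j$ pairs of roots off the unit circle. Among irreducible $\alpha\in\mathcal B(F)$, let

- $\mathcal E$ consist of those lying in $\mathcal B^0$ at every infinite place;
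- $\mathcal H_v$ consist of those lying in $\mathcal B^1$ at $v$ and in $\mathcal B^0$ at the other infinite places.

The class number formulas for $E_\alpha$ and $F_\alpha$ give
$$\operatorname{vol}\big(T_\alpha(F)\backslash T_\alpha(\mathbb A)\big)=\begin{cases}\kappa L(0,\eta_\alpha)&\alpha\in\mathcal E,\\ 2\kappa L'(0,\eta_\alpha)&\alpha\in\mathcal H_v.\end{cases}\tag{2.1}$$

### 2.2. Local zeta functions

Set $H=\mathrm{GL}_{n,F}$, $G'=\mathrm{Res}_{E/F}\mathrm{GL}_n$, and $S=\{\gamma\in G':\gamma\bar\gamma=1\}$. Let $Y\subset S\times F^n$ be the locus where
$$\delta(\gamma,u)=\det(u,\gamma u,\dots,\gamma^{n-1}u)$$
is invertible. A point of $Y$ over $\alpha$ is the same as a linear isomorphism $y:F_\alpha\cong F^n$, with $\gamma$ multiplication by $t$ and $u=y(1)$. Thus $Y\to\mathcal B$ is an $H$-torsor. For a function $\phi_v$ on $S(F_v)\times F_v^n$, put
$$O_v(\alpha,s)=\int_{Y_\alpha(F_v)}\phi_v(y)\,\tilde\eta(\delta(y))\,|\delta(y)|_{E_v}^{s/2}\,dy,$$
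where $H(\mathcal O_v)$ has volume $1$ for finite $v$.

For $v\nmid\mathfrak d$, let $\phi_v$ be the characteristic function of the integral points. Then $O_v(\alpha,s)$ vanishes unless $\alpha$ is integral. In that case, put $R=\mathcal O_{E_v}[t]\cap F_{\alpha,v}$. We have
$$O_v(\alpha,s)=\sum_{\Lambda\supset R}\big(\eta(\varpi_v)q_v^{-s}\big)^{\operatorname{length}(\Lambda/R)},\tag{2.2}$$
where $\Lambda$ runs over $R$-lattices in $F_{\alpha,v}$.

For split $v$, identify $S(F_v)=G(F_v)$. Here $\tilde\eta(\delta)$ depends only on $\det\gamma$. We take $\phi_v=\tilde\eta(\delta)^{-1}f_v\otimes1_{\mathcal O_v^n}$, multiplied by the ratio of the Haar measures.

**Lemma 2.1.** *At the remaining finite places one can choose $\overline{\mathbb Q}$-valued test functions $\phi_v$ so that, for every finite $v$ and regular $\alpha$,*
$$O_v(\alpha,s)=L_v(s,\eta_\alpha)\,P_v(\alpha,q_v^{-s}),$$
*with $P_v(\alpha,X)\in\overline{\mathbb Q}[X^{\pm1/2}]$ and $P_v(\alpha,1)=\mathrm{SO}(\alpha,f_v)$.*

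*Proof.* We work over $F_v$. For a test function $\phi'$ on $S\times F^n\times(F^n)^*$, define $O(\alpha,\xi,s)$ as above, evaluating the third variable at $\mathrm{Tr}(\xi\,y^{-1}(\cdot))$. Fix a lattice $\Lambda_0\subset V$.

Smooth transfer for the Jacquet–Rallis comparison [Zha14, Xue14] provides a $\phi'$ such that
$$O(\alpha,\xi,0)=\int_{G}f_v(g\gamma g^{-1})1_{\Lambda_0}(gu)\,dg\tag{2.3}$$
if $(V_\xi,t,1)\cong(V,\gamma,u)$, and $O(\alpha,\xi,0)=0$ if $V_\xi\not\cong V$. Composing with a $\overline{\mathbb Q}$-linear projection $\mathbb C\to\overline{\mathbb Q}$ makes $\phi'$ algebraic-valued.

For inert $v\nmid\mathfrak d$, the fundamental lemma [Yun11, BP21a, Zha21] says that $\phi'$ may be the characteristic function of the integral points. For split $v$ we may take $\phi'=\phi_v\otimes1_{\mathcal O^n}$. In all cases set $\phi_v=\phi'(\cdot,\cdot,0)$.

Write $F_\alpha=\prod F_i$ as a product of fields. As the conjugacy class of $\gamma$ is closed, $O(\alpha,\xi,s)$ is a finite $\overline{\mathbb Q}[q^{\pm s/2}]$-linear combination of products of integrals over the $F_i^\times$. For small $\xi_i$ these satisfy
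$$\int\phi_1(x)\phi_2(\xi_i/x)\eta_i(x)|x|^sd^\times x=\phi_2(0)\zeta(s,\phi_1,\eta_i)+\eta_i(\xi_i)|\xi_i|^s\phi_1(0)\zeta(-s,\phi_2,\eta_i),\tag{2.4}$$
where $\zeta$ is Tate's zeta integral. Keeping only the first term for every $i$ gives $O_v(\alpha,s)$. This proves that $P_v$ is a Laurent polynomial.

On each class of small $\xi$ modulo norms, both sides of (2.3) are polynomials in the valuations of those $\xi_i$ with $\eta_i=1$. Take the coefficient of the product of these valuations, and sum over the classes.

By (2.4), the left side gives $P_v(\alpha,1)\prod_{\eta_i\ne1}2L(0,\eta_i)$. Integrating first over $T_\alpha=\prod T_i$, the right side gives $\mathrm{SO}(\alpha,f_v)\prod_{\eta_i\ne1}\operatorname{vol}(T_i)$. Finally $2L(0,\eta_i)=\operatorname{vol}(T_i)$, both being $1$ if $\eta_i$ is unramified and $2$ otherwise. ∎

For $\alpha\in\mathcal B(F)$ define
$$L(s,\alpha)=\prod_{v<\infty}O_v(\alpha,s).$$
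This vanishes unless $\alpha$ is regular, because of $v_1$. For irreducible $\alpha$, its order of vanishing at $0$ is at least the number of complex places of $F_\alpha$.

Suppose $\alpha$ is reducible. Then $P_{v_0}(\alpha,1)=0$, since cusp forms have no non-elliptic regular orbital integrals. Moreover $L(0,\eta_\alpha)$ is rational, and vanishes if $F_\alpha$ has a complex place (here we use $d\ge2$). Hence
$$L(0,\alpha)=0,\qquad L'(0,\alpha)\in\overline{\mathbb Q}\log q_{v_0},\tag{2.5}$$
and $L'(0,\alpha)=0$ unless $\alpha\in\mathcal B^0$ at every infinite place.

### 2.3. Archimedean test functions

Fix, once and for all, a smooth function $b$ on $Y(\mathbb R)$ with support proper over $\mathcal B(\mathbb R)$, such that $m(s)=\int_{Y_\alpha}b\,|\delta|^s\,dy$ is independent of $\alpha$ and equals $1+O(s^2)$. For example, take a cutoff function on $\{|\delta|=1\}$ times an even function of $\log|\delta|$.

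A *test datum* is an expression $\chi=\chi_0+s\chi_1$ with $\chi_i\in C_c^\infty(\mathcal B(\mathbb R))$. It determines $\phi=\chi\,b\,\tilde\eta(\delta)^{-1}$, whose orbital integral is $m(s)\chi(\alpha)$. We write $\chi\sim\chi'$ if $\chi_0=\chi_0'$ on $\mathcal B^0\cup\mathcal B^1$ and $\chi_1=\chi_1'$ on $\mathcal B^0$.

At any place, identify $\phi$ with the function
$$\tilde\phi(x,u)=\tilde\eta(x)^{n-1}\phi(x\bar x^{-1},u)$$
on $G'\times F^n$. The center $\mathfrak Z$ of $U(\mathfrak{gl}_n)$ acts on archimedean test functions by holomorphic differentiation in $x$. Let $p_z$ be the symmetric polynomial attached to $z\in\mathfrak Z$ by Harish-Chandra.

The operators in the next lemma are those studied in [EFK95].

**Lemma 2.2.** *There is a differential operator $\mathsf R_{z,s}$ on $\mathcal B(\mathbb R)$, polynomial in $s$, that carries the orbital integral of $\phi\in C_c^\infty(Y(\mathbb R))$ to that of $z\phi$. With $W_\rho=\det(x_k^{\rho_l})$, it satisfies*
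$$\mathsf R_{z,0}=W_\rho^{-1}\circ p_z(x\partial_x)\circ W_\rho,\qquad \mathsf R_{z,s}1=p_z((1-s)\rho).$$

*Proof.* Put $\delta_0=\delta\cdot(\det\gamma)^{(1-n)/2}$. The average of $\tilde\phi$ over $H(\mathbb R)$ against $\eta^n|\det|^s$ is locally a constant times $\delta_0^{-s}O(\alpha,s)$, and $z$ commutes with this averaging. So we may take $\mathsf R_{z,s}=\delta_0^s\circ z\circ\delta_0^{-s}$, acting on invariant functions. It can be computed on the complexification $\mathrm{GL}_n\times\mathbb C^n$. The first formula is then Harish-Chandra's formula for radial parts.

For the second, it suffices to treat $s=-m$ with $m\ge0$ even. The quotient $z\delta^m/\delta^m$ is an invariant regular function on $\{\delta\ne0\}\subset M_n\times\mathbb C^n$, hence a polynomial in the coefficients of $\alpha$. It is homogeneous of degree $0$, hence constant. So $\delta^m(\cdot,u)$ lies in a single isotypic component of $\mathbb C[\mathrm{GL}_n]$.

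The formula $\delta=u\wedge\gamma(u\wedge\gamma(\cdots))$ exhibits $\delta^m$ as a matrix coefficient of $(\bigwedge^1\otimes\dots\otimes\bigwedge^{n-1})^{\otimes m}$. Its restriction to diagonal matrices is a multiple of a power of the Vandermonde determinant, and involves the highest weight of this representation. Therefore $\delta_0^m$ belongs to the highest weight $m\rho$, on which $z$ acts by $p_z((m+1)\rho)$. ∎

We write $\mathsf R_z\chi$ for the test datum $\mathsf R_{z,s}\chi$ modulo $s^2$.

### 2.4. The relative trace formula

Given a test datum $\chi_v$ for each $v\mid\infty$, form the finite sum
$$J(s)=\sum_{\alpha\in\mathcal B(F)}L(s,\alpha)\prod_{v\mid\infty}m(s)\chi_v(\alpha).\tag{2.6}$$

Let $\mathbb T$ be the spherical Hecke algebra at the split places $v\nmid\mathfrak d$. All constructions of §2 and §3 apply with $f*t$ in place of $f$, for $t\in\mathbb T$.

We will repeatedly *separate eigenvalues*. This means the following: if an absolutely convergent sum $\sum a_{\mathfrak c}\,\mathfrak c(t)$, over characters $\mathfrak c$ of $\mathbb T$ arising from unitary representations, vanishes for all $t$, then every $a_{\mathfrak c}=0$. It is a consequence of the Stone–Weierstrass theorem. By [Ram15], each $\mathfrak c$ belongs to at most one cuspidal representation of $G'(\mathbb A)$.

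**Proposition 2.3.** *There is an expansion $J(s)=\sum_\Pi J_\Pi(s)$ into holomorphic functions, converging absolutely and uniformly near $s=0$. It is indexed by the cuspidal $\Pi$ for which $L(s,\Pi,\mathrm{As}^{(-1)^{n-1}})$ has a pole at $1$, and $\mathbb T$ acts on $J_\Pi$ through $\Pi$. Moreover:*

1. *$J_\Pi$ modulo $s^2$ depends only on the equivalence classes of the $\chi_v$.*
2. *Replacing $\chi_v$ by $\mathsf R_z\chi_v$ multiplies $J_\Pi$ modulo $s^2$ by $p_z(\lambda_v)$. Here $\lambda_v$ is, up to a sign fixed by the conventions, the holomorphic infinitesimal character of $\Pi_v$.*
3. *If $\chi_{v,0}$ vanishes on $\mathcal B^0$ for one $v$, then $J_\Pi(0)=0$. If this happens for two places, then also $J_\Pi'(0)=0$.*

*Proof.* As $\phi=\otimes\phi_v$ is supported in $Y$ at infinity, unfolding shows that for $\operatorname{Re}s>1$,
$$J(s)=\int_{H(F)\backslash H(\mathbb A)}\sum_{\gamma\in S(F)}\sum_{u\ne0}\phi(h^{-1}\gamma h,h^{-1}u)\,\eta(h)|h|^{-s}dh.$$

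Write $\tilde\phi(x,u)=\int_{H(\mathbb A)}\phi^\sharp(xh',u)\eta(h')^{n-1}dh'$. At a split place we may take $\phi^\sharp_v$ to be a multiple of $f_v\otimes1_{K_v}\otimes1_{\mathcal O^n}$. At an inert $v\nmid\mathfrak d$ we may take the characteristic function of the integral points. Now $\phi^\sharp$ is an absolutely convergent sum of tensors $f'\otimes\Psi$, and for each of these the integral is
$$\iint K_{f'}(h,h')\,\Big(\sum_{u\ne0}\Psi(h^{-1}u)\Big)|h|^{-s}\eta(h)^n\eta(h')^{n-1}\,dh\,dh',$$
where $K_{f'}$ is the automorphic kernel on $G'$.

Integrate $h'$ over the central $\mathbb R_{>0}$ first. Because of $v_0$, the resulting kernel is cuspidal, and its spectral expansion converges in the space of rapidly decreasing functions. The integral over $h'$ is the Flicker–Rallis period, which detects the stated pole. The integral over $h$ is Flicker's integral for $L(s,\Pi,\mathrm{Ad})$ against a mirabolic Eisenstein series [Fli88]. There is no pole at $s=0$, since $\phi(\cdot,0)=0$. We index the terms so that $\mathbb T$ acts through $\Pi$; note that $\Pi$ and $\Pi^\vee$ have the same Asai $L$-functions.

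Claims (1) and (3) hold for $J$ by the vanishing properties of $L(s,\alpha)$. They follow for $J_\Pi$ by separating eigenvalues. Claim (2) follows in the same way from Lemma 2.2. ∎

## 3. The Green current of the diagonal

An embedding $k\to\mathbb C$ induces, through $\tau_0$, a real place $v$ of $F$. The corresponding complex fiber $X_v$ of $\mathcal X$ is the Shimura variety of the hermitian space that has signature $(n-1,1)$ at $v$, is positive definite at the other infinite places, and agrees with $V$ at the finite places.

Regular elements have no eigenvalue $1$ on the tangent space at a fixed point, so $\mathcal T(f)$ is generically transverse to the diagonal. Hence
$$\operatorname{ht}(f)\equiv\sum_\alpha\operatorname{ht}_{\widehat{\mathcal L}}\mathcal C(\alpha,f)+\frac1{2d}\sum_{v\mid\infty}\mathcal G_v,\qquad\mathcal G_v=\int_{\mathcal T(f)_v}g\wedge\mathrm{pr}_1^*\Omega.\tag{3.1}$$
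In this section we compute $\mathcal G_v$.

### 3.1. The trace formula for $\mathrm U(n-1,1)$

For $\lambda\in\rho+\mathbb Z^n$ put $W_\lambda=\det(x_k^{\lambda_l})$. The letter $\sigma$ will denote a positive root $e_i-e_j$, and $a=\langle\rho,\sigma\rangle=j-i$.

On $\mathcal B^1$, order the roots of $\alpha$ as $(ye^r,ye^{-r},x_3,\dots,x_n)$ with $r>0$. Expanding along the first two rows gives
$$W_\lambda=\sum_\sigma W_{\lambda,\sigma}\cdot2\sinh(\langle\lambda,\sigma\rangle r),\tag{3.2}$$
with $W_{\lambda,\sigma}$ independent of $r$. For a suitably signed Weyl denominator $W_M$ of $M=\mathrm U(1)\times\mathrm U(n-2)$, we have
$$W_\rho/W_M=2\sinh r\prod_{l\ge3}(2\cosh r-x_l/y-y/x_l).\tag{3.3}$$

We use two standard character formulas of Harish-Chandra.

- The traces of a function $h$ on the principal series are the Fourier transform over $M\times\mathbb R$ of $|W_\rho/W_M|\,\mathrm{SO}(\cdot,h)$. The function $W_{\rho,\sigma}/W_M$ is, up to sign, an irreducible character of $M$. On the corresponding principal series with exponent $e^{\nu r}$, the infinitesimal character satisfies $\langle\rho,\rho\rangle-\langle\lambda,\lambda\rangle=(a^2-\nu^2)/2$.
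- For $\lambda$ dominant and regular, $(-1)^{n-1}$ times the sum of the discrete series characters with parameter $\lambda$ equals $W_\lambda/W_\rho$ on $\mathcal B^0$, and equals $-2\sum_\sigma e^{-\langle\lambda,\sigma\rangle r}W_{\lambda,\sigma}/W_\rho$ on $\mathcal B^1$.

For an even function $\psi$ on $\mathbb R$, put
$$\widehat\psi(\nu)=\int_{\mathbb R}\psi e^{\nu r}dr,\qquad\widetilde\psi(\nu)=2\int_0^\infty\psi e^{-\nu r}dr,\qquad\mathcal P_\sigma\psi=\sum_{m\ge0}\widetilde\psi(a+2m)\frac{W_{\rho+m\sigma}}{W_\rho}.$$
Summing geometric series shows that, at each point of $\mathcal B^0$, the value $\mathcal P_\sigma\psi$ is the integral of $\psi$ against a bounded, exponentially decreasing kernel. Note also that
$$W_{\rho+m\sigma}=-W_{\rho-(a+m)\sigma},\qquad W_{\rho+m\sigma}=0\ \text{ for }-a<m<0.\tag{3.4}$$

**Lemma 3.1.** *Let $h$ be a Schwartz function on $\mathrm U(n-1,1)$ with trace zero on the discrete series. If $\mathrm{SO}(\cdot,h)=\sum_\sigma\psi_\sigma(r)W_{\rho,\sigma}/W_\rho$ on $\mathcal B^1$, then $\mathrm{SO}(\cdot,h)=\sum_\sigma\mathcal P_\sigma\psi_\sigma$ on $\mathcal B^0$.*

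*Proof.* Weyl's integration formula, applied to the sum of the discrete series characters, gives
$$\frac1{n!}\int_{\mathrm U(1)^n}W_\rho\,\mathrm{SO}(\cdot,h)\,\overline{W_\lambda}=\sum_{\sigma,\sigma'}\frac{\widetilde\psi_\sigma(\langle\lambda,\sigma'\rangle)}{(n-2)!}\int_{\mathrm U(1)^{n-1}}W_{\rho,\sigma}\overline{W_{\lambda,\sigma'}}.$$
A term on the right is nonzero only if a permutation carries $(\lambda,\sigma')$ to $(\rho+m\sigma,\sigma)$ for some $m$. It then equals $\widetilde\psi_\sigma(a+2m)$ times the sign of the permutation. By (3.4) we must have $m\ge0$. ∎

Take $\psi\in C_c^\infty(\mathbb R)$ even. The invariant Paley–Wiener theorem [CD90] gives a compactly supported $h$ as in the lemma, with $\psi_\sigma=\psi$ and all other components zero. We take its traces on the two constituents of any reducible unitary principal series to be equal.

Apply the trace formula for the anisotropic group defining $X_v$ to $h\otimes f$. Only irreducible $\alpha$ contribute. Using (2.1), and expanding characters in terms of standard modules, we obtain
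$$\kappa\sum_{\alpha\in\mathcal E}L(0,\alpha)\mathcal P_\sigma\psi+2\kappa\sum_{\alpha\in\mathcal H_v}L'(0,\alpha)\,\psi\,\frac{W_{\rho,\sigma}}{W_\rho}=\sum_{\mathfrak c,\nu}c_{v,\sigma}(\mathfrak c,\nu)\,\widehat\psi(\nu).\tag{3.5}$$
Here $\mathfrak c$ runs over characters of $\mathbb T$. The parameter $\nu$, taken modulo sign, runs over a discrete set of imaginary numbers together with finitely many real ones. By Weyl's law, $\sum_{\mathfrak c}\sum_{|\nu|\le T}|c_{v,\sigma}(\mathfrak c,\nu)|$ grows polynomially in $T$. By continuity, (3.5) also holds for smooth $\psi$ whose derivatives all have Gaussian decay.

### 3.2. A special test datum

Fix an even $\omega\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$, and decompose
$$2e^{-a|r|}=\psi_\sigma^\flat+\psi_\sigma^\sharp,\qquad\psi_\sigma^\flat=-2\omega(r)\sinh(a|r|).$$
The function $\psi_\sigma^\sharp$ is smooth.

Expanding the logarithm and using (3.4) gives, on $\mathcal B^0$,
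$$W_\rho\log|D|=-\sum_\sigma\sum_{m\ne0}\frac{W_{\rho+m\sigma}}{|m|}=\sum_\sigma\Big(\sum_{m\ge0}\frac{W_{\rho+m\sigma}}{a+m}-\sum_{m\ge1}\frac{W_{\rho+m\sigma}}m\Big).\tag{3.6}$$
On the other hand, $\widetilde{\psi^\flat_\sigma}(a+2m)=\frac1{a+m}-\frac1m$ up to an exponentially small error. So $\log|D|-\sum\mathcal P_\sigma\psi_\sigma^\flat$ is a symmetric real analytic function on $\mathrm U(1)^n$, and extends smoothly to $\mathcal B(\mathbb R)$.

We may therefore fix a test datum $\chi^*=\chi^*_0+s\chi^*_1$, depending only on $n$, such that

- $\chi_0^*=1$ near the closure of $\mathcal B^0$, and $\chi_0^*=\omega(r)$ on $\mathcal B^1$;
- $2\chi_1^*=\log|D|-\sum_\sigma\mathcal P_\sigma\psi_\sigma^\flat$ on $\mathcal B^0$.

By (3.2), we have $\chi_0^*=-\sum_\sigma\psi_\sigma^\flat W_{\rho,\sigma}/W_\rho$ on $\mathcal B^1$.

### 3.3. Integrals of the Green current

**Proposition 3.2.** *We have*
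$$\mathcal G_v=\kappa\sum_{\alpha\in\mathcal E}L(0,\alpha)\big(\log|D(\alpha)|_v-2\chi_1^*\big)-2\kappa\sum_{\alpha\in\mathcal H_v}L'(0,\alpha)\chi_0^*+\sum_{\mathfrak c}\mathcal R_v(\mathfrak c),$$
*where*
$$\mathcal R_v(\mathfrak c)=\sum_{\sigma,\nu}c_{v,\sigma}(\mathfrak c,\nu)\Big(\frac{4a}{a^2-\nu^2}-\widehat{\psi_\sigma^\flat}(\nu)\Big).$$
*The fraction is to be read as $0$ when $\nu^2=a^2$.*

*Proof.* Give $X_v$ the Kähler form $2\pi\Omega$, with Lefschetz operator $\mathsf L$, Laplacian $\square$, and heat kernel $k_t$. The Kähler identities give
$$g=2\pi(\mathsf L_1^*+\mathsf L_2^*)\int_0^\infty(k_t-k_\infty)\,dt.$$
This current has wave front set in the conormal bundle of the diagonal, and integrable singularities along any transverse submanifold. So we may integrate it over $\mathcal T=\mathcal T(f)_v$ under the integral sign.

Let $\mathsf H$ act on $j$-forms by $j-n+1$. As $\mathcal T$ and $\square$ commute with the Lefschetz $\mathfrak{sl}_2$, we find
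$$\mathcal G_v=2\int_0^\infty\operatorname{Str}\big(\mathcal T\,\mathsf L\mathsf L^*(k_t-k_\infty)\big)dt=\int_0^\infty\operatorname{Str}\big(\mathcal T\,\mathsf H^2(k_t-k_\infty)\big)dt.$$

Now $\operatorname{Str}(\mathcal T\mathsf H^2k_t)$ is the trace of $h_t\otimes f$, where $h_t$ is the heat kernel of the virtual representation $\mathcal V=\sum(-1)^j(j-n+1)^2\bigwedge^j\mathfrak p$ of the maximal compact subgroup. By Kuga's lemma, $\square$ acts by $\langle\rho,\rho\rangle-\langle\lambda,\lambda\rangle$ on forms of infinitesimal character $\lambda$.

Since $\square\ge0$, a discrete series meeting $\bigwedge^j\mathfrak p$ has parameter $\rho$, and then $j=n-1$. So $h_t$ has trace zero on the discrete series.

The character of $\mathcal V$ on $M$ is $2\prod_{l\ge3}(2-x_l/y-y/x_l)$. Differentiating (3.2) and (3.3) at $r=0$ shows that this equals $\sum_\sigma2a\,W_{\rho,\sigma}/W_M$. Thus Lemma 3.1 applies to $h_t$ with
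$$\psi_{\sigma,t}(r)=2a\,(2\pi t)^{-1/2}e^{-a^2t/2-r^2/2t},\qquad\int_0^\infty\psi_{\sigma,t}\,dt=2e^{-a|r|}.$$

Hence $\int_0^T\operatorname{Str}(\mathcal T\mathsf H^2k_t)dt$ is the sum over $\sigma$ of the left side of (3.5) at $\psi_\sigma^T=\int_0^T\psi_{\sigma,t}dt$. Write $\psi_\sigma^T=\psi_\sigma^\flat+(\psi_\sigma^T-\psi_\sigma^\flat)$. The first summand gives the first two terms in the proposition. The second is smooth, so by (3.5) it contributes
$$\sum c_{v,\sigma}(\mathfrak c,\nu)\Big(2a\int_0^Te^{-t(a^2-\nu^2)/2}dt-\widehat{\psi_\sigma^\flat}(\nu)\Big).$$
The heat trace converges as $t\to\infty$. So any growing exponentials cancel, and the terms $2aT$ with $\nu^2=a^2$ add up to $T\operatorname{Str}(\mathcal T\mathsf H^2k_\infty)$. Subtract these and let $T\to\infty$. ∎

### 3.4. A differential equation

For even $\psi\in C_c^\infty(\mathbb R\smallsetminus0)$, the function $\mathcal P_\sigma\psi$ is real analytic on $\mathrm U(1)^n$. So there is a test datum $\chi^{\sigma,\psi}$ with

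- $\chi_0=0$ near the closure of $\mathcal B^0$, and $\chi_0=\psi\,W_{\rho,\sigma}/W_\rho$ on $\mathcal B^1$;
- $2\chi_1=\mathcal P_\sigma\psi$ on $\mathcal B^0$.

Define an even polynomial $p_{z,\sigma}(\nu)=p_z(\rho+\frac{\nu-a}2\sigma)$.

**Proposition 3.3.** *We have $\mathsf R_z\chi^{\sigma,\psi}\sim\chi^{\sigma,\,p_{z,\sigma}(\partial)\psi}$. If $p_z(\rho)=0$, then $p_{z,\sigma}(\partial)\psi_\sigma^\sharp$ lies in $C_c^\infty(\mathbb R\smallsetminus0)$, and*
$$\mathsf R_z\chi^*\sim\sum_\sigma\chi^{\sigma,\,p_{z,\sigma}(\partial)\psi_\sigma^\sharp}.$$

*Proof.* On $\mathcal B^1$, the operator $\mathsf R_{z,0}$ acts on $\psi\,W_{\rho,\sigma}/W_\rho$ through $p_{z,\sigma}(\partial)$. If $p_z(\rho)=0$, this kills $e^{\pm ar}$. This proves the claim about supports, and both equivalences on $\mathcal B^1$.

For smooth even $\psi$, integration by parts shows that $(p_{z,\sigma}(\partial)\psi)^\sim-p_{z,\sigma}\widetilde\psi$ is an odd polynomial. By (3.4), its contribution to $\mathcal P_\sigma$ is half of a sum over all $m\in\mathbb Z$, which is a distribution supported on $D=0$. Therefore
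$$\mathsf R_{z,0}\mathcal P_\sigma\psi=\mathcal P_\sigma(p_{z,\sigma}(\partial)\psi)\quad\text{on }\mathcal B^0.$$
This proves the first equivalence.

Next put $\Xi=\sum_\sigma\mathcal P_\sigma(2e^{-a|r|})-\log|D|$, so that $\sum_\sigma\mathcal P_\sigma\psi_\sigma^\sharp=\Xi+2\chi_1^*$. By (3.4) and (3.6),
$$W_\rho\,\Xi=\sum_\sigma\Big(\sum_{m\ge0}\frac{W_{\rho+m\sigma}}{a+m}+\sum_{m\ge1}\frac{W_{\rho+m\sigma}}m\Big)=\sum_\sigma\sum_{m\ne0}\frac{W_{\rho+m\sigma}}m.$$
Recall that $\sum_{m\ne0}e^{im\theta}/m+i\theta$ is locally constant away from $2\pi\mathbb Z$, and that $\sum\sigma=2\rho$. So $W_\rho\Xi$ is locally equal to $-2\,\partial_tW_{t\rho}|_{t=1}$ plus a linear combination of the monomials $x^{w\rho}$, $w\in S_n$. If $p_z(\rho)=0$, Lemma 2.2 now gives
$$\mathsf R_{z,0}\,\Xi=-2\,\partial_tp_z(t\rho)|_{t=1}=2\,\partial_s(\mathsf R_{z,s}1)|_{s=0}.$$
Thus on $\mathcal B^0$ the datum $\mathsf R_z\chi^*$ has constant term $0$. Its coefficient of $s$ is
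$$\tfrac12\mathsf R_{z,0}(\Xi+2\chi_1^*)=\tfrac12\sum_\sigma\mathcal P_\sigma(p_{z,\sigma}(\partial)\psi_\sigma^\sharp),$$
as required. ∎

## 4. Heights of derived CM cycles

In this section we prove Theorem C.

### 4.1. Uniformization

The intersection of a Hecke correspondence with the diagonal parametrizes points $A$ of $\mathcal X$ together with a unitary $\gamma\in\operatorname{End}_{\mathcal O_E}(A)[1/\mathfrak d]$ lying in a given double coset. The part of the refined intersection $\mathcal T(f)\cdot\Delta$ on which $\gamma$ has characteristic polynomial $\alpha$ is $\mathcal C(\alpha,f)$. Such an $\alpha$ is regular, and lies in $\mathcal B^0$ at all infinite places by positivity of the Rosati involution.

The complex points of $\mathcal C(\alpha,f)$ are indexed by conjugacy classes $\gamma$ in $G(F)$ and cosets $g\in T_\alpha(F)\backslash G(\mathbb A_f)/K$, with multiplicities $f(g^{-1}\gamma g)$. There are $n$ classes over $\alpha$ in $\mathrm U(n-1,1)$. By (2.1), and the vanishing of non-elliptic orbital integrals at $v_0$,
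$$\deg\mathcal C(\alpha,f)_{\mathbb C}=n\kappa L(0,\alpha).\tag{4.1}$$

Let $p\nmid\mathfrak d$. An embedding $\iota:k\to\overline{\mathbb Q}_p$ induces, through $\tau_0$, a place $v$ of $F$. If $v$ is inert, the basic locus at $\iota$ is uniformized by the unitary Rapoport–Zink space $\mathcal N$ of signature $(n-1,1)$ [RSZ20, Mih22]. The uniformizing group is that of the totally definite hermitian space which is nonsplit at $v$ and agrees with $V$ at the other finite places. Along this locus, $\mathcal C(\alpha,f)$ has the same description as above, with the cosets at $v$ replaced by the derived fixed cycle $\mathcal C(\gamma)$ of $\gamma$ on $\mathcal N$.

There are no other vertical components. Indeed, a CM abelian variety in characteristic $p$ is isogenous to one over $\overline{\mathbb F}_p$ [Oor73]. So a vertical curve of fixed points comes from a positive-dimensional reduced Rapoport–Zink space. In our signature, only the basic space at an inert place has positive dimension [GHN19].

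Suppose $\alpha$ is reducible. The heights of horizontal components, taken modulo logarithms of primes dividing $\mathfrak d$, do not depend on $g_{v_0}$. Neither do the degrees of vertical components. Summing over $g_{v_0}$ first produces a non-elliptic orbital integral of $f_{v_0}$, and so
$$\operatorname{ht}_{\widehat{\mathcal L}}\mathcal C(\alpha,f)\equiv0\qquad(\alpha\text{ reducible}).\tag{4.2}$$
From now on $\alpha\in\mathcal E$. We assume it is integral away from $\mathfrak d$, as otherwise both sides of Theorem C vanish.

### 4.2. An application of the averaged Colmez formula

Let $x=(A,\gamma)$ be a point of the generic fiber. The field $E_\alpha$ acts on $\mathcal L_x^{-1}$ through an embedding $\tau$ extending $\bar\tau_0$. Choose an abelian variety $B$ with CM by $\mathcal O_{E_\alpha}$ and an $E_\alpha$-isogeny $B\to A$.

Fix $\iota$ and $v$ as above. Every $\mathcal O_{E_v}$-lattice $\Lambda$ in
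$$V_v=\operatorname{Hom}_{E_v}(V_vA_0,V_vA)$$
determines an abelian variety isogenous to $A$, and hence an integral structure on $\mathcal L_x^{-1}\otimes_\iota\overline{\mathbb Q}_p$. Write this as $p^{-\mu(\Lambda)}$ times a fixed one. Let $\Lambda_A$ and $\Lambda_B$ be the lattices of $A$ and $B$, and put
$$\mu_\iota(x)=\mu(\Lambda_A)-\tfrac12\big(\mu(\Lambda_B)+\mu(\Lambda_B^\vee)\big).$$

**Lemma 4.1.** *Let $d_\alpha$ be the norm of the discriminant of $F_\alpha/F$. Then*
$$\operatorname{ht}_{\widehat{\mathcal L}}(x)\equiv-\frac1{nd}\Big(\frac{L'(0,\eta_\alpha)}{L(0,\eta_\alpha)}+\frac12\log d_\alpha\Big)-\sum_{p\nmid\mathfrak d}\sum_\iota\frac{\mu_\iota(x)\log p}{[k:\mathbb Q]}.$$

*Proof.* Yuan–Zhang define $h(B,\tau)$ as half the height of the tensor product of the $\tau$-quotient of $\operatorname{Lie}(B)^\vee$ with the corresponding line for $B^\vee$. The CM types of $B$ and $B_0=A_0\otimes_{\mathcal O_E}\mathcal O_{E_\alpha}$ differ only at $\{\tau,\bar\tau\}$. For such a nearby pair, their formula (§§1.2–1.3 of [YZ18]) reads
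$$h(B,\tau)+h(B_0,\bar\tau)=-\frac1{nd}\Big(\frac{L'(0,\eta_\alpha)}{L(0,\eta_\alpha)}+\frac12\log\mathrm{Nm}\operatorname{disc}(E_\alpha/F_\alpha)\Big).$$
The last discriminant is supported at $\mathfrak d$.

Away from $\mathfrak d$, the product of the two lines for $B_0$ is that for $A_0$ tensored with the inverse different of $E_\alpha/E$. Hence $h(B_0,\bar\tau)\equiv h(A_0,\tau_0)+\frac1{2nd}\log d_\alpha$.

Finally, the quasi-isogenies $B\to A$ and $B^\vee\to A^\vee\to A$ identify the product of the two lines for $B$ isometrically with $\operatorname{Lie}(A)_{\bar\tau_0}^{-2}$. The discrepancy between the integral structures at $\iota$ is $2\mu_\iota(x)$. ∎

### 4.3. Split factors

Fix $v\nmid\mathfrak d$ and write $F_{\alpha,v}=\prod_{i\in I}F_i$. Let $F_i/F_v$ have ramification index $e_i$, residue degree $d_i$, and different $\mathfrak D_i$. Decompose $I=I_s\sqcup I_{in}$ according to whether $E\otimes_FF_i$ is split or a field.

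For $i\in I_s$, the corresponding summand of $V_v$ is $V_i^+\oplus V_i^-$, a sum of two dual $F_i$-lines. For lattices in such a line put $[\Lambda:\Lambda']=\int(1_\Lambda-1_{\Lambda'})\,d^\times x$. Choose dual $\mathcal O_{F_i}$-lattices $\Lambda^\pm\subset V_i^\pm$. Then
$$w_i(\Lambda)=[\Lambda\cap V_i^+:\Lambda^+]+[\Lambda\cap V_i^-:\Lambda^-]$$
does not depend on this choice.

**Lemma 4.2.** *If $\iota\tau$ induces the factor $V_i^\pm$, then $\mu(\Lambda)-\mu(\Lambda')=e_i^{-1}[\Lambda\cap V_i^\pm:\Lambda'\cap V_i^\pm]$.*

*Proof.* Let $T\mapsto\mathfrak M(T)$ be Kisin's fully faithful tensor functor on lattices in crystalline representations, with Eisenstein polynomial $\mathsf E(u)$. Put $\mathbb D(T)=\varphi^*\mathfrak M(T)/\mathsf E$, with its Hodge filtration. On Tate modules of $p$-divisible groups this recovers de Rham homology (§§1.2 and 1.4 of [Kis10]). So the integral structure attached to $\Lambda$ is $\operatorname{gr}^{-1}\mathbb D(\Lambda)$.

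Let $\Lambda_1=\Lambda\cap V_i^\pm$, of rank $h$ over $\mathbb Z_p$. It is the Tate module of a one-dimensional formal group. We claim that
$$\operatorname{gr}^{-1}\mathbb D(\Lambda_1)=\operatorname{gr}^{-1}\mathbb D(\Lambda).$$

The filtration on $T=\bigwedge^h\Lambda\otimes(\det\Lambda_1)^{-1}$ has jumps in $\{0,1,2\}$, so $\mathfrak M=\mathfrak M(T)$ is stable under $\varphi$. The primitive invariant vector of $T$ gives an $e\in\mathfrak M\smallsetminus p\mathfrak M$ with $\varphi(e)=e$. If $e\in(p,u)\mathfrak M$, then $e=\varphi^j(e)\in(p,u^{p^j})\mathfrak M$ for all $j$, which is impossible. So $e$ is primitive in $\mathfrak M/\mathsf E$.

Since $\varphi:\mathbb D(T)\to\mathfrak M/\mathsf E$ kills $\operatorname{Fil}^1$, the vector $e$ is primitive in $\operatorname{gr}^0\mathbb D(T)$. In other words,
$$\det\mathbb D(\Lambda_1)\to\operatorname{gr}^{-1}\mathbb D(\Lambda)\otimes\textstyle\bigwedge^{h-1}\operatorname{gr}^0\mathbb D(\Lambda)$$
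is a split injection. This proves the claim.

Now choose an $\mathcal O_{F_i}$-lattice $\Lambda_2\subset\Lambda_1$. Its formal group is a Lubin–Tate group. The valuation of the derivative of the isogeny with kernel $\Lambda_1/\Lambda_2$ is the sum of the valuations of the nonzero points of the kernel. A point of exact order $\varpi_i^m$ has valuation $e_i^{-1}/\#(\mathcal O_{F_i}/\varpi_i^m)^\times$. This is $e_i^{-1}$ times the multiplicative volume of the corresponding coset of $\Lambda_2$. ∎

### 4.4. The basic locus

For $\xi\in F_{\alpha,v}^\times$ put $N_i=\operatorname{ord}_i(\xi\mathfrak D_i)+1$. The class of $\xi$ modulo norms is given by the parities of the $N_i$ with $i\in I_{in}$. Call $\xi$ *even* if $V_\xi$ contains a self-dual lattice, and *odd* otherwise. Let $\Gamma\subset T_\alpha(F_v)$ be generated by the elements $(\varpi_i,\varpi_i^{-1})$ for $i\in I_s$. It has covolume $1$.

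For odd $\xi$, identify $(V_\xi,t,1)$ with a triple $(\mathbb V,\gamma,u)$, where $\mathbb V$ is the space of special quasi-homomorphisms on $\mathcal N$. Let $\mathcal Z(u)$ be the Kudla–Rapoport divisor, and put
$$\operatorname{Int}(\xi)=\mathcal Z(u)\cdot\mathcal C(\gamma).$$

By uniformization, $\mathcal C(\gamma)$ has finitely many components modulo $\Gamma$. By the Shimura–Taniyama formula, a point $x$ has basic reduction at an inert place exactly when $\iota\tau$ induces a factor $i(x)\in I_{in}$. In that case $\mu_\iota(x)$ is independent of $B$. Define
$$h(\xi)=\deg\big(\mathcal L\mid\mathcal C(\gamma)^{\rm vert}/\Gamma\big)-\sum_{x\bmod\Gamma}\mu_\iota(x),$$
where $x$ runs over the geometric generic points of the horizontal part.

Let $Z(\xi,X)$ be the sum (2.2), with $X=q_v^{-s}$, restricted to the lattices $R\subset\Lambda\subset\xi^{-1}R^\vee$. Here $R^\vee$ is the dual for the trace form. This is the orbital integral $O(\alpha,\xi,s)$ from the proof of Lemma 2.1.

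The fundamental lemma says that $Z(\xi,1)$ is the number of self-dual $t$-stable lattices in $V_\xi$ containing $1$. As $p>n$, the arithmetic fundamental lemma of Zhang [Zha21] and Mihatsch–Zhang [MZ24] applies. In its semi-Lie algebra form it says that
$$\operatorname{Int}(\xi)=-\partial_XZ(\xi,1)\qquad(\xi\text{ odd}).\tag{4.3}$$

**Lemma 4.3.** *Fix large $N_i$ for $i\in I_{in}$, defining an odd class, and put $N_i=N$ for all $i\in I_s$. Then*
$$\lim_{N\to\infty}N^{-|I_s|}\operatorname{Int}(\xi)=\sum_{x\bmod\Gamma}\frac{N_{i(x)}}{2e_{i(x)}}-h(\xi).$$

*Proof.* For a component $C$ of $\mathcal C(\gamma)$, the function $u\mapsto\mathcal Z(u)\cdot C$ vanishes outside a lattice.

Suppose $C$ is vertical. If $C\subset\mathcal Z(u)$, Grothendieck–Messing theory identifies the conormal bundle of $\mathcal Z(u)$ along $C$ with $\mathcal L|_C$. Also, $\mathcal Z(u)\cap C$ does not change when a small vector is added to $u$. So our function is locally constant, and equals $-\deg\mathcal L|_C$ near $0$.

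Suppose $x$ is a horizontal point. Let $o(u)\in\mathcal L_x^{-1}[1/p]$ be the image of the crystalline realization of $u$ in $\operatorname{gr}^{-1}$. It is linear with respect to $\tau$, so it depends only on the component of $u$ at $i=i(x)$. By Grothendieck–Messing theory, the contribution of $x$ is at most $\max(1,\operatorname{ord}_po(u))$, and equals $\operatorname{ord}_po(u)$ for small $u$.

The average of the valuations of $o(u)$ with respect to $\Lambda_B$ and $\Lambda_B^\vee$ is $\operatorname{ord}_po(u)-\mu_\iota(x)$. This changes in the same way as $N_i/2e_i$ when $u$ is rescaled, and when the polarization is multiplied by an element of $F_i^\times$. Hence
$$\operatorname{ord}_po(u)=\mu_\iota(x)+N_i/2e_i+c,$$
where $c$ depends only on the isogeny class of the $i$-th factor of the $p$-divisible group. That class is determined by $(F_i,\iota\tau)$. The possible embeddings $\iota\tau$ are conjugate over $E_v$, so $c$ depends only on $F_i$.

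To see that $c=0$, apply (4.3) in rank $[F_i:F_v]$ to a polynomial for which $R=\mathcal O_{F_i}$. One may take $t=(y+\epsilon)/(y-\epsilon)$, where $y$ generates $\mathcal O_{F_i}$ and $\epsilon=-\bar\epsilon$ is a unit of $E_v$. The Hodge filtration of a fixed point is then determined by the character of $\mathcal O_{F_i}$ on $\mathcal L^{-1}$. So the fixed locus is étale over a base change of $\operatorname{Spf}\mathcal O_{F_i}$, and has no vertical part. Moreover $\mu_\iota=0$ at all of its points. Thus (4.3) says that $d_iN_i/2$ is a fixed multiple of $N_i/2e_i+c$ for all large even $N_i$, and so $c=0$.

Return to the general case, and write $u=u_{in}+u_s$. We must sum $\mathcal Z(u_{in}+\gamma'u_s)\cdot C$ over $C$ modulo $\Gamma$ and over $\gamma'\in\Gamma$. As a function of $\gamma'u_s$, each summand is bounded, compactly supported, and constant near $0$. The number of $\gamma'$ for which $\gamma'u_s$ lies in any fixed lattice is asymptotic to $N^{|I_s|}$. The lemma follows. ∎

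Put
$$h_v=\sum_{\xi\text{ odd}}h(\xi),\qquad w_i=\sum_{\xi\text{ even}}\ \sum_{\Lambda\bmod\Gamma}w_i(\Lambda),$$
where $\xi$ runs over classes modulo norms, and $\Lambda$ over the self-dual $t$-stable lattices in $V_\xi$. Let $\beta_v=\operatorname{length}(\mathcal O_{F_{\alpha,v}}/R)$.

**Proposition 4.4.** *We have*
$$h_v-\frac12\sum_{i\in I_s}d_iw_i=\partial_XP_v(\alpha,1)-\beta_vP_v(\alpha,1).$$

*Proof.* Put $\tilde Z=X^{-\beta_v}Z$ and $Q=X^{-\beta_v}P_v$. We must compute $Q'(1)$.

The involution $\Lambda\mapsto\xi^{-1}\Lambda^\vee$ shows that for even $\xi$,
$$\partial_X\tilde Z(\xi,1)=\tfrac12\textstyle\sum_{i\in I}d_i(N_i-1)\cdot\tilde Z(\xi,1).\tag{4.4}$$

For large $N_i$, formula (2.4) shows that $\tilde Z$ is affine in each of the quantities $X^{d_iN_i}$ for $i\in I_s$ and $(-X^{d_i})^{N_i}$ for $i\in I_{in}$. Its constant term is $X^{-\beta_v}O_v(\alpha,s)$.

On each class of $\xi$, fix the signs $(-1)^{N_i}$ and regard $\tilde Z$ as a function of independent variables $N_i$. Let $\Sigma(X)$ be the sum of these functions over all classes. The terms involving inert $N_i$ cancel, leaving
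$$\Sigma(X)=\prod_{i\in I_{in}}\frac2{1+X^{d_i}}\cdot\sum_{I'\subset I_s}C_{I'}(X)\prod_{i\in I'}\frac{1-X^{d_iN_i}}{1-X^{d_i}},$$
with Laurent polynomials $C_{I'}$. Abbreviate $C=C_{I_s}$ and $C_i=C_{I_s\smallsetminus i}$. Comparing constant terms gives $Q=\sum C_{I'}\prod_{i\in I_s\smallsetminus I'}(1-X^{d_i})$, so
$$Q'(1)=C'(1)-\textstyle\sum_{i\in I_s}d_iC_i(1).\tag{4.5}$$

By the fundamental lemma, $\Sigma(1)$ is the sum of $\int_{T_\alpha(F_v)}1_\Lambda(x)\,dx$ over even $\xi$ and over $\Lambda$ modulo $\Gamma$. For a test function $\Psi$ on $V_i^+\oplus V_i^-$ and large $N_i$, the integral over the $i$-th factor of the torus is
$$N_i\Psi(0)+\sum_\pm\int_{V_i^\pm}(\Psi-\Psi(0)1_{\Lambda^\pm})\,d^\times x.$$
Extracting the coefficient of $\prod_{j\in I_s\smallsetminus i}N_j$ shows that $C_i(1)=w_i$.

By (4.3) and (4.4), the polynomials $\operatorname{Int}(\xi)$ sum over the odd classes to $\frac12\sum_Id_i(N_i-1)\Sigma(1)-\Sigma'(1)$. This equals
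$$\sum_{I'\subset I_s}\prod_{i\in I'}N_i\cdot\Big[\frac{C_{I'}(1)}2\Big(\sum_{I_{in}}d_iN_i+\sum_{I_s\smallsetminus I'}d_i(N_i-1)\Big)-C'_{I'}(1)\Big].$$
Take the limit in Lemma 4.3, and then the constant term in the inert variables. The result is
$$-h_v=\tfrac12\textstyle\sum_{I_s}d_iC_i(1)-C'(1).$$
Combining this with (4.5) proves the proposition. ∎

### 4.5. Proof of Theorem C

Put $M_v=\kappa L(0,\eta_\alpha)\prod_{v'\ne v}P_{v'}(\alpha,1)$. By (2.1) and uniformization, the vertical components and the terms $-\mu_\iota(x)$ from basic points contribute $M_vh_v\log p/[k:\mathbb Q]$ for each $\iota$ inducing $v$. The proportion of such $\iota$ is $[F_v:\mathbb Q_p]/d$, so the total is $M_vh_v\log q_v/d$.

Now fix a point $x$ and $i\in I_s$. Each of $V_i^\pm$ is induced by a proportion $e_id_i[F_v:\mathbb Q_p]/2nd$ of the embeddings $\iota$. By Lemma 4.2, these contribute $-d_iw_i(\Lambda_A)\log q_v/2nd$ to the height of $x$. The sum of $w_i(\Lambda_A)$ over all $x$, with multiplicities, is $nM_vw_i$.

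Lemma 4.1, formula (4.1) and Proposition 4.4 therefore give
$$\operatorname{ht}_{\widehat{\mathcal L}}\mathcal C(\alpha,f)\equiv-\frac\kappa dL(0,\alpha)\Big(\frac{L'(0,\eta_\alpha)}{L(0,\eta_\alpha)}+\frac{\log d_\alpha}2\Big)+\sum_{v\nmid\mathfrak d}\frac{M_v}d\big(\partial_XP_v(\alpha,1)-\beta_vP_v(\alpha,1)\big)\log q_v.$$
Finally, $\log|\mathrm{Nm}\,D(\alpha)|\equiv\log d_\alpha+2\sum\beta_v\log q_v$. The Euler factors at $v\mid\mathfrak d$ contribute only algebraic multiples of $\log q_v$ to $L'(0,\alpha)$. Theorem C follows. ∎

## 5. The height calculations

From now on, $J$ and $J_\Pi$ are formed with the datum $\chi^*$ at every infinite place. We write $J[\chi]_v$ when the datum at $v$ is replaced by $\chi$. For a character $\mathfrak c$ of $\mathbb T$, put $J_{\mathfrak c}=J_\Pi$ if $\mathfrak c$ belongs to a $\Pi$ as in Proposition 2.3, and $J_{\mathfrak c}=0$ otherwise.

### 5.1. Comparison of the geometric sides

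The Lefschetz fixed point formula and (4.1) give $\operatorname{Lef}(f)=n\kappa J(0)$. Separating eigenvalues,
$$\operatorname{Lef}_{\mathfrak c}(f)=n\kappa J_{\mathfrak c}(0).\tag{5.1}$$

Substitute Theorem C, (4.2) and Proposition 3.2 into (3.1). The discriminant terms cancel. In view of (2.5), what remains is
$$\operatorname{ht}(f)\equiv-\frac1{2d}\sum_{\mathfrak c}\Big(2\kappa J_{\mathfrak c}'(0)-\sum_{v\mid\infty}\mathcal R_v(\mathfrak c)\Big).\tag{5.2}$$

Similarly, for even $\psi\in C_c^\infty(\mathbb R\smallsetminus0)$, the left side of (3.5) is exactly $2\kappa J[\chi^{\sigma,\psi}]_v'(0)$. Separating eigenvalues,
$$\sum_\nu c_{v,\sigma}(\mathfrak c,\nu)\widehat\psi(\nu)=2\kappa J_{\mathfrak c}[\chi^{\sigma,\psi}]_v'(0).\tag{5.3}$$

### 5.2. The non-cohomological terms

**Lemma 5.1.** *Let $c(\nu)$ have the support and growth described after (3.5). If $\sum c(\nu)\widehat\psi(\nu)=0$ for all even $\psi\in C_c^\infty(\mathbb R\smallsetminus0)$, then $c=0$.*

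*Proof.* The even distribution $\sum c(\nu)\cosh(\nu r)$ is supported at $0$. Apply a constant coefficient operator that kills exactly the finitely many terms with $\nu$ real. The Fourier transform of the result is both a polynomial and a discrete measure, so it vanishes. Only finitely many terms now remain, and they vanish by analyticity. ∎

**Proposition 5.2.** *Unless $\mathfrak c$ belongs to some $\Pi\in\mathcal A$, we have $J_{\mathfrak c}(0)=0$, and the term indexed by $\mathfrak c$ in (5.2) vanishes.*

*Proof.* If $\mathfrak c$ belongs to no $\Pi$ as in Proposition 2.3, then (5.3) and Lemma 5.1 show that all $c_{v,\sigma}(\mathfrak c,\nu)$ vanish. So assume that it belongs to such a $\Pi$.

Apply (5.3) to $(p_{z,\sigma}(\partial)-p_z(\lambda_v))\psi$. The right side vanishes by Propositions 2.3 and 3.3. Lemma 5.1 then shows that
$$c_{v,\sigma}(\mathfrak c,\nu)\ne0\ \Longrightarrow\ p_{z,\sigma}(\nu)=p_z(\lambda_v)\text{ for all }z.\tag{$*$}$$

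As $\Pi$ is conjugate self-dual and not in $\mathcal A$, there are $v$ and $z$ with $p_z(\rho)=0$ and $p_z(\lambda_v)=1$. Replacing $\chi^*$ by $\mathsf R_z\chi^*$ at $v$ does not change $J_\Pi$ modulo $s^2$, whatever the data at the other places. But the constant term of $\mathsf R_z\chi^*$ vanishes on $\mathcal B^0$.

Proposition 2.3(3) now gives $J_\Pi(0)=0$. It also shows that the right side of (5.3) vanishes at every $v'\ne v$. Hence $\mathcal R_{v'}(\mathfrak c)=0$ for $v'\neq v$.

At $v$, Proposition 3.3 and (5.3) give
$$2\kappa J_\Pi'(0)=\sum_{\sigma,\nu}c_{v,\sigma}(\mathfrak c,\nu)\,\big(p_{z,\sigma}(\partial)\psi_\sigma^\sharp\big)^{\wedge}(\nu).$$
By $(*)$, every $\nu$ that occurs has $p_{z,\sigma}(\nu)=1$, and so $\nu^2\ne a^2$. For such $\nu$ the last transform is
$$p_{z,\sigma}(\nu)\Big(\frac{4a}{a^2-\nu^2}-\widehat{\psi_\sigma^\flat}(\nu)\Big).$$
This is clear for imaginary $\nu$, and follows in general by analytic continuation. Thus $2\kappa J_\Pi'(0)=\mathcal R_v(\mathfrak c)$. ∎

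### 5.3. The cohomological terms

Let $\Pi\in\mathcal A$. Each archimedean component of $\Pi$ is the unique generic representation of $\mathrm{GL}_n(\mathbb C)$ with the infinitesimal character of the trivial representation. The finite part of $\Pi$ is defined over $\overline{\mathbb Q}$ [Clo90].

Both periods in the proof of Proposition 2.3 factor into local functionals [Fli88, Fli91]. For arbitrary test data, this gives
$$J_\Pi(s)=C_\Pi\,L(s,\Pi,\mathrm{Ad})\prod_{v\mid\mathfrak d}Q_v(s)\prod_{v\mid\infty}\theta(\chi_v,s).$$

Here $\theta$ is a local Flicker integral for a fixed additive character, and depends only on $n$. It is holomorphic at $0$, because the archimedean $L$-factor is [BP21b].

The function $Q_v$ is the local Flicker integral attached to $\phi_v$, divided by the local $L$-factor. The local Whittaker and $H$-equivariant functionals are unique up to scalars, so they may be chosen over $\overline{\mathbb Q}$. Then $Q_v$ is a $\overline{\mathbb Q}$-linear combination of rational powers of $q_v^s$. Normalizing the additive characters outside $\mathfrak d$ only introduces further powers of this kind, by the product formula.

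**Lemma 5.3.** *We have $\theta(\chi^*,0)\ne0$ and $\theta(\chi^{\sigma,\psi},0)=0$. If $\Pi$ is supercuspidal above $v_0$, then $C_\Pi L(0,\Pi,\mathrm{Ad})\theta(\chi^*,0)^d$ is algebraic.*

*Proof.* For the first two claims it suffices, by (5.1) and Proposition 2.3(3), to find one simple function with nonzero Lefschetz number. Take a cusp form $f_{v_0}$ with a nonzero elliptic orbital integral. By weak approximation there is a $\gamma\in G(F)$ whose characteristic polynomial lies in $\mathcal E$, and at which this orbital integral is nonzero. Take the other $f_v$ nonnegative and nonzero at $\gamma$. Shrink the support of $f_{v_1}$ until no other element of $\mathcal E$ contributes. Then (4.1) shows that $\operatorname{Lef}(f)\ne0$.

For the last claim, note that §2.4 applies to arbitrary algebraic-valued $\phi_v$ at the nonsplit places dividing $\mathfrak d$. Choose them with $Q_v(0)\ne0$.

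At a split place, the local functional equation shows that $Q_v(0)$ is a nonzero multiple of the trace of $f_v$ on the local component of $\Pi$. Characters do not vanish identically on the regular set. So we can make these factors nonzero as well, keeping $f_{v_0}$ cuspidal and $f_{v_1}$ regularly supported.

For such data, $J(0)=\sum L(0,\eta_\alpha)\prod P_v(\alpha,1)$ is algebraic, and it remains so after applying any algebraic-valued $t\in\mathbb T$. By Proposition 2.3, only members of $\mathcal A$ of bounded level contribute at $s=0$. These are finite in number and have algebraic Hecke eigenvalues. Hence $J_\Pi(0)$ is algebraic, and the claim follows. ∎

*Proof of Theorem A.* The formula for $\operatorname{Lef}(f)$ follows from (5.1) and Proposition 5.2.

Let $\Pi\in\mathcal A$ have Hecke character $\mathfrak c$. If $\Pi$ is not supercuspidal above $v_0$, then $J_\Pi$ vanishes for all test data, and $\Pi$ contributes nothing by (5.3). Otherwise Lemma 5.3 gives
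$$J_\Pi'(0)\equiv J_\Pi(0)\Big(\frac{L'(0,\Pi,\mathrm{Ad})}{L(0,\Pi,\mathrm{Ad})}+d\,\frac{\theta'(\chi^*,0)}{\theta(\chi^*,0)}\Big).$$

Applying $(*)$ to the Casimir element shows that $c_{v,\sigma}(\mathfrak c,\nu)=0$ unless $\nu=\pm a$. For each $\sigma$ fix an even $\psi_\sigma\in C_c^\infty(\mathbb R\smallsetminus0)$ with $\widehat{\psi_\sigma}(a)=\widehat{\psi_\sigma^\flat}(a)$. Then (5.3) gives
$$\mathcal R_v(\mathfrak c)=-2\kappa J_\Pi(0)\sum_\sigma\frac{\theta'(\chi^{\sigma,\psi_\sigma},0)}{\theta(\chi^*,0)}.$$

Substitute these two formulas into (5.2), which by Proposition 5.2 is a finite sum over $\mathcal A$, and use (5.1). This proves Theorem A with
$$c_n=-\frac{\theta'(\chi^*,0)+\sum_\sigma\theta'(\chi^{\sigma,\psi_\sigma},0)}{n\,\theta(\chi^*,0)}.\tag{5.4}$$
Every ingredient of this expression depends only on $n$. ∎

### 5.4. Isolating a representation

*Proof of Corollary B.* Let $v_0$ be the given split place. Choose a split place $v_1$ not dividing the original $\mathfrak d$, and replace $K_{v_1}$ by an Iwahori subgroup $\mathcal I$. There are finitely many constituents in the cohomology at this level. So we can choose $f^{v_1}$, cuspidal at $v_0$, with trace $1$ on $\pi^{v_1}$ and killing all constituents not isomorphic to $\pi$ away from $v_1$.

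What remains is a nonzero virtual Iwahori-spherical representation of $\mathrm{GL}_n(F_{v_1})$. Its minimal Jacquet module is nonzero, because the minimal Jacquet modules of the irreducible ones are linearly independent [Zel80]. By Casselman's character formula, there is a strictly dominant $\lambda$ for which $f_{v_1}=1_{\mathcal I\varpi^\lambda\mathcal I}$ has nonzero trace on it. Elements of $\mathcal I\varpi^\lambda\mathcal I$ have eigenvalues of distinct valuations, so they are regular semisimple. Thus $f=f^{v_1}\otimes f_{v_1}$ is as required.

For any such $f$, only the Hecke character of $\pi$ contributes to $\operatorname{Lef}(f)$. By Theorem A it belongs to some $\Pi\in\mathcal A$, which is then the base change of $\pi$. The height formula of Theorem A reduces to the single term indexed by $\Pi$. ∎
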